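# An improved upper bound for multicolour Ramsey numbers, and a problem of Erdős

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $r(t;\ell)$ be the $\ell$-colour Ramsey number of $K_t$. We prove that
$$r(t;\ell)\le \ell^{\ell t}\exp\big(-c\,t/\log^2(2\ell)\big)$$
for an absolute constant $c>0$, once $t$ exceeds a polynomial in $\ell$. In all earlier bounds, the exponent saved over the Erdős–Szekeres bound decayed polynomially in $\ell$. Ours is larger than the best of them by a factor of order $\ell$. We also determine the leading exponent in Erdős's 1962 problem on independent $s$-sets in $K_t$-free graphs whenever $s/t\to0$ or $s/t\to\infty$.

## 1. Introduction

Let $r(t;\ell)$ be the least $N$ such that every $\ell$-colouring of the edges of $K_N$ contains a monochromatic $K_t$. Logarithms are natural, $\ell\ge2$, and $L=\log(2\ell)$ throughout.

### Previous results

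The lower bound was improved by Conlon and Ferber [CF], Wigderson [W] and Sawin [S], and then in [CP, ALM]. The current record for fixed $\ell\ge3$ is Bradač's bound $r(t;\ell)=\Omega(2^{(\ell-1)t/2})$ [B].

The argument of Erdős and Szekeres [ES] gives $r(t;\ell)\le\ell^{\ell t}$. Campos, Griffiths, Morris and Sahasrabudhe [CGMS] obtained the first exponential improvement for $\ell=2$. For general $\ell$, the known bounds have the form $r(t;\ell)\le e^{-\delta t}\ell^{\ell t}$ for large $t$, with $\delta$ of the following order.

| Source | $\delta$ |
|---|---|
| Balister et al. [BBC+] | $\ell^{-12}$ |
| Narang and Tang [NT] | $\ell^{-9}L^{-6}$ |
| Yang and Mao [YM] | $\ell^{-2}L^{-4}$ |
| Jo [J] | $\ell^{-1}L^{-2}$ |

### New results

We remove the polynomial loss.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all $\ell\ge2$ and $t\ge C\ell^2L^6$,*
$$r(t;\ell)\le \ell^{\ell t}\exp\left(-\frac{c\,t}{\log^2(2\ell)}\right).$$

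The range of $t$ is the same as in [J]. Theorem 1 follows from an off-diagonal bound. For a vector $v\in\mathbb R_{>0}^\ell$ write
$$|v|=\sum_i v_i,\qquad H(v)=\sum_i v_i\log\frac{|v|}{v_i}.$$
The Erdős–Szekeres bound says that if $K_N$ is coloured so that every clique of colour $i$ has at most $v_i$ vertices, then
$$N\le \frac{|v|!}{v_1!\cdots v_\ell!}\le e^{H(v)}.\tag{1}$$

**Theorem 2.** *There are absolute constants $c,C>0$ with the following property. Let $t_1,\dots,t_\ell$ be positive integers with sum $T$ and maximum $m\le T/2$. Put $D=\log(T/m)$, and suppose $T\ge C\ell^3L^8/D^2$. If $K_N$ is $\ell$-coloured so that every clique of colour $i$ has at most $t_i$ vertices, then*
$$\log N\le H(t_1,\dots,t_\ell)-\frac{c\,TD}{\ell L^3}.$$

The off-diagonal bound of [J] gives a saving only when $\max t_i<2\min t_i$. Theorem 2 has no condition on $\min t_i$.

Sawin [S] related $r(t;\ell)$ to a problem of Erdős [E]. Let $c_{s,t}$ be the infimum, over $K_t$-free graphs, of the probability that $s$ independent uniformly random vertices form an independent set (repetitions are allowed). Erdős conjectured that $c_{s,t}=(t-1)^{1-s}$, and Nikiforov [Ni] disproved this. For $s,t\ge3$, exact values are known only in a few small cases; see [S, BP]. As a short consequence of Bradač's theorems, we obtain the correct exponent away from the diagonal.

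**Theorem 3.**

1. *For fixed $s\ge3$ and $t\to\infty$, we have $c_{s,t}=t^{-\binom s2}(\log t)^{O_s(1)}$.*
2. *For fixed $t\ge3$ and $s\to\infty$, we have $c_{s,t}=s^{-(t-2+o(1))s}$.*
3. *If $s\to\infty$ and $t/s\to\infty$, then $\log(1/c_{s,t})\sim\frac12s^2\log(t/s)$.*
4. *If $t\to\infty$ and $s/t\to\infty$, then $\log(1/c_{s,t})\sim st\log(s/t)$.*

These results fall short of settling the central question: for large $t$, is $\log r(t;\ell)$ of order $\ell t$, of order $\ell t\log\ell$, or in between? Theorem 1 concerns the dependence on $\ell$. For two colours, specialised bounds such as [GNNW, CFW] are numerically much stronger.

### Method

A *book* consists of a monochromatic clique, its *spine*, and a set of common neighbours in the same colour, its *pages*. We use the book algorithm of [CGMS, BBC+]. Following [GNNW, J], we compare the resulting book with an off-diagonal bound.

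Earlier proofs first pass to a set in which every colour has nearly the expected minimum degree. This step costs a factor of $\ell$. A relative deficit $\varepsilon$ in one colour only guarantees an excess of about $\varepsilon/\ell$ in another.

We instead keep the deficits. In an extremal vertex set their weighted average is small, although individual deficits may be large. We give each colour its own spine length, just long enough to pay for its own deficit. The cost of the book algorithm depends on the sum of the spine lengths, so only the average deficit matters.

Apart from (1) and the Schur product theorem, the proof of Theorems 1 and 2 is self-contained.

## 2. A correlation inequality

The next lemma is a version of the geometric lemma of [BBC+], and is proved by their method of power series with nonnegative coefficients. Related refinements appear in [NT, YM]. Our power series is built from a product of the kind used in Newman's rational approximation of $|x|$ [Ne].

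**Lemma 4.** *There is an absolute constant $C_1\ge1$ with the following property. Let $X$ be a finite nonempty set, let $|I|\le\ell$, and let $(z_i)_{i\in I}$ be real positive semidefinite matrices indexed by $X$. Choose $x,y\in X$ independently and uniformly. Let $\mathcal G$ be the event that $z_i(x,y)\ge-1$ for all $i\in I$, and let $Z$ be the maximum of $1$ and the numbers $z_i(x,y)$. Then, for some $\lambda\ge1$,*
$$\mathbb P(\mathcal G\text{ and }Z\ge\lambda)\ge\exp\big(-C_1\ell L\log^2(2+\lambda)\big).$$

*Proof.* Put $b=\lceil L\rceil$ and $\delta=1/(2\ell)$, so that $2\cdot9^{-b}\le\delta$. The entire function
$$P(u)=\prod_{j\ge0}(1+2^{-j}u)^{2b}$$
has nonnegative Taylor coefficients and is nonnegative on $\mathbb R$. For $u\ge1$, each ratio $|1-2^{-j}u|/(1+2^{-j}u)$ is at most $1$, and the one with $2^j\le u<2^{j+1}$ is at most $1/3$. Hence
$$P(-u)\le9^{-b}P(u)\qquad(u\ge1).\tag{2}$$

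Let $P_0$ and $P_1$ be the even and odd parts of $P$, and put $Q=(1+\delta)P_0+P_1$. All three have nonnegative coefficients. On $\mathbb R$ we have $P_0\ge1$ and $w:=P_1/P_0\in[-1,1]$. Thus $Q>0$, and
$$\frac{P_1}{Q}=\frac{w}{1+\delta+w}.$$
The right side is increasing in $w$ and is at most $1/2$. If $u\le-1$, then (2) gives
$$1+w(u)=\frac{P(u)}{P_0(u)}\le\frac{2P(u)}{P(-u)}\le\delta,$$
and so $P_1(u)/Q(u)\le(\delta-1)/(2\delta)=\frac12-\ell$.

Define
$$F\big((u_i)_{i\in I}\big)=\Big(1+\sum_{i\in I}\frac{P_1(u_i)}{Q(u_i)}\Big)\prod_{i\in I}Q(u_i).$$
The denominators cancel, so $F$ is entire, has nonnegative coefficients, and satisfies $F(0)\ge1$. By the Schur product theorem, every entrywise product of the matrices $z_i$ is positive semidefinite, and hence has nonnegative average entry. Therefore
$$\mathbb E\,F\big((z_i(x,y))_{i\in I}\big)\ge1.\tag{3}$$

Outside $\mathcal G$, the first factor of $F$ is at most $1+\ell/2-\ell\le0$, so $F\le0$. On $\mathcal G$, all the $|z_i(x,y)|$ are at most $Z$, so $F\le\ell\,(2P(Z))^\ell$. Splitting the product at $2^j=Z$ gives
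$$\log P(Z)\le2b\big((1+\log_2Z)\log(1+Z)+2\big).$$
Thus $F\le\exp(C_0\ell L\log^2(2+Z))$ on $\mathcal G$, for an absolute constant $C_0>0$.

Now split according to $2^j\le Z<2^{j+1}$, and use $\log(2+2^{j+1})\le2\log(2+2^j)$. From (3) we obtain
$$1\le\sum_{j\ge0}\mathbb P(\mathcal G\text{ and }Z\ge2^j)\exp\big(4C_0\ell L\log^2(2+2^j)\big).$$
Take $C_1=4C_0+2$. If the conclusion failed for every $\lambda=2^j$, the right side would be at most $\sum_{j\ge0}(2+2^j)^{-4}<1$, a contradiction. ∎

## 3. Books with unequal spines

Fix an $\ell$-colouring of a complete graph. Write $N_i(x)$ for the neighbourhood of $x$ in colour $i$, and $N_i(A)=\bigcap_{x\in A}N_i(x)$. For nonempty vertex sets $X,Y$, not necessarily disjoint, put
$$d_i(X,Y)=\min_{x\in X}\frac{|N_i(x)\cap Y|}{|Y|}.$$

**Lemma 5.** *There is an absolute constant $C_2$ with the following property. Let $0<\gamma\le1/(2\ell)$ and $J=\log(1/\gamma)$. Let $k_1,\dots,k_\ell$ be integers, each at least $18J^2/\gamma$. Let $I\subseteq[\ell]$, and let $X,Y$ be nonempty vertex sets such that*
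$$d_i:=d_i(X,Y)\ge\gamma^2\quad(i\in I),\qquad \log|X|\ge C_2\,\ell J^3\sum_{i=1}^\ell k_i.$$
*Then there are a colour $i$ and a clique $A\subseteq X$ of colour $i$ and size $k_i$ such that either $i\notin I$, or*
$$|N_i(A)\cap Y|\ge(d_ie^{-3\gamma})^{k_i}|Y|.$$

*Proof.* Note that $\gamma\le1/4$ and $J\ge L>1$. Put
$$\alpha_i=\gamma/k_i,\qquad\Lambda=18J^2/\gamma^2.$$
The hypothesis on $k_i$ says that $\alpha_i\Lambda\le1$.

**The algorithm.** We maintain a set $U\subseteq X$, a clique $A_i\subseteq X$ of each colour $i\in[\ell]$, and a set $Y_i\subseteq Y$ for each $i\in I$. They satisfy $U\subseteq N_i(A_i)$ for all $i$, and $Y_i\subseteq N_i(A_i)$ for $i\in I$. Initially $U=X$, $A_i=\varnothing$ and $Y_i=Y$. We stop as soon as $|A_i|=k_i$ for some $i$.

At the start of a step, put $p_i=d_i(U,Y_i)$ for $i\in I$. This is positive by (5) below. For each $x\in U$, choose $M_i(x)\subseteq N_i(x)\cap Y_i$ of size exactly $p_i|Y_i|$, and define
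$$z_i(x,y)=\frac1{\alpha_i}\left(\frac{|M_i(x)\cap M_i(y)|}{p_i^2|Y_i|}-1\right).$$
The matrix $\alpha_iz_i$ is the Gram matrix of the functions $p_i^{-1}\mathbf 1_{M_i(x)}-1$ with respect to the uniform measure on $Y_i$. So $z_i$ is positive semidefinite. Also,
$$\frac{|N_i(y)\cap M_i(x)|}{|M_i(x)|}\ge p_i\big(1+\alpha_iz_i(x,y)\big).\tag{4}$$

Apply Lemma 4 on $U$ to obtain $\lambda$, and put $\beta=\exp(-C_1\ell L\log^2(2+\lambda))$. There are two kinds of step, and we give each step a weight $\rho\ge1$.

* **Extension, if $\lambda\le\Lambda$.** By averaging, there is $x\in U$ for which
$$U'=\{y\in U:z_i(x,y)\ge-1\text{ for all }i\in I\}$$
has size at least $\beta|U|$. We check below that $|U'|\ge2$. So some colour $i$ has $|N_i(x)\cap U'|\ge|U'|/(2\ell)$. Add $x$ to $A_i$ and replace $U$ by $N_i(x)\cap U'$. If $i\in I$, also replace $Y_i$ by $M_i(x)$. The weight is $\rho=1$.

* **Boost, if $\lambda>\Lambda$.** By averaging, there are $i\in I$ and $x\in U$ for which $\{y\in U:z_i(x,y)\ge\lambda\}$ has size at least $\beta|U|/\ell$. Replace $U$ by this set and $Y_i$ by $M_i(x)$. The weight is
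$$\rho=\frac{\log(1+\alpha_i\lambda)}{\log(1+\alpha_i\Lambda)}.$$

Both kinds of step preserve the stated inclusions.

**Densities.** Fix $i\in I$. By (4), an extension in colour $i$ multiplies $p_i$ by at least $1-\alpha_i$, and a boost in colour $i$ multiplies it by at least $1+\alpha_i\lambda$. A step in another colour shrinks $U$ and leaves $Y_i$ unchanged, so it does not decrease $p_i$. There are at most $k_i$ extensions in colour $i$, and $(1-\alpha_i)^{k_i}\ge1-\gamma$. Hence at all times
$$1\ge p_i\ge(1-\gamma)d_i\prod(1+\alpha_i\lambda)\ge\gamma^3\prod(1+\alpha_i\lambda),\tag{5}$$
where the product is over the boosts made so far in colour $i$.

Since $\log(1+\alpha_i\Lambda)\ge\alpha_i\Lambda/2=9J^2/(\gamma k_i)$, it follows that
$$\sum_{\text{boosts in colour }i}\rho\;\le\;\frac{\gamma k_i}{3J}.\tag{6}$$
In particular, the total weight of all steps is at most $2\sum_ik_i$.

**The size of $U$.** In a boost, (5) gives $1+\alpha_i\lambda\le\gamma^{-3}$. Using $u/(1+u)\le\log(1+u)\le u$, we get $\rho\ge\gamma^3\lambda/\Lambda$. So in a step of either kind,
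$$\lambda\le\rho\Lambda\gamma^{-3}\le\rho\gamma^{-10}.$$
Consequently,
$$\log^2(2+\lambda)\le(11J+\log\rho)^2\le144J^2\rho.$$
Put $B=145C_1\ell J^3$. Then $\beta/(2\ell)\ge e^{-B\rho}$, so a step of weight $\rho$ retains at least an $e^{-B\rho}$ fraction of $U$.

Take $C_2=435C_1$, so that $\log|X|\ge3B\sum_ik_i$. By induction, $|U|\ge e^B$ before every step. In an extension this gives $|U'|\ge\beta e^B\ge2\ell$, as required. The algorithm can therefore always continue. Since the total weight is bounded, it stops with $|A_i|=k_i$ for some $i$.

**The pages.** Suppose this colour $i$ belongs to $I$. By (5), each of its $k_i$ extensions retains at least a fraction $(1-\gamma)d_i\ge e^{-2\gamma}d_i$ of $Y_i$. Each of its boosts retains at least a fraction $\gamma^3=e^{-3J}$, and by (6) there are at most $\gamma k_i/(3J)$ of them. Thus
$$|Y_i|\ge(d_ie^{-3\gamma})^{k_i}|Y|.$$
Take $A=A_i$. ∎

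## 4. The upper bound

### Proof of Theorem 2

**Parameters.** We have $\log2\le D\le L$. Put
$$\gamma=\frac{aD}{\ell L^3},\qquad J=\log(1/\gamma),$$
where $a\le1/32$ is a positive absolute constant. Then $\gamma\le1/(2\ell)$, $\gamma\le D/32$, and $J\le(4+\log(1/a))L$. Choose $a$ so small that $a(4+\log(1/a))^3\le1/(456C_2)$, and then choose $C$ sufficiently large. This ensures that
$$57C_2\,\ell J^3\gamma\le\frac D8,\qquad\frac{\gamma T}{\ell}\ge\frac{18J^2}{\gamma}.\tag{7}$$
In particular, $\gamma T\ge\ell$.

**An extremal set.** Call a pair $(Y,v)$ *admissible* if $Y$ is a nonempty vertex set, $v$ is an integer vector with $1\le v_i\le t_i$, and every clique of colour $i$ in $Y$ has at most $v_i$ vertices. Define
$$\Psi(Y,v)=\log|Y|-H(v)+\gamma\max\{0,\;|v|-3T/4\}.$$
We shall prove that $\Psi\le0$ for every admissible pair. Applied to the whole vertex set, this gives
$$\log N\le H(t_1,\dots,t_\ell)-\gamma T/4,$$
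which is the theorem with $c=a/4$.

Let $(Y,v)$ maximise $\Psi$, and suppose that $\Psi(Y,v)>0$. Write $n=|v|$. By (1), we must have $n>3T/4$. Hence $v_i\le m\le2n/3$ for every $i$. Since $T/m\ge2$,
$$H(v)\ge n\log\frac nm\ge\frac{3T}4\log\frac{3T}{4m}\ge\frac{3TD}8.$$
It follows that
$$\log|Y|>H(v)-\gamma T/4\ge TD/4.\tag{8}$$
Together with (7), this gives $|Y|\ge1/\gamma$.

**Every book in $Y$ is small.** Put $q_i=e^\gamma v_i/n$. We claim that every clique $A\subseteq Y$ of colour $i$ and size $k\ge1$ satisfies
$$|N_i(A)\cap Y|\le q_i^k\exp\Big(-\frac{k^2}{6v_i}\Big)|Y|.\tag{9}$$

We may assume that $Y'=N_i(A)\cap Y$ is nonempty. Then $k\le v_i-1$, and $(Y',v-ke_i)$ is admissible, where $e_i$ is the $i$th unit vector. By maximality,
$$\log|Y'|\le\log|Y|+H(v-ke_i)-H(v)+\gamma k.$$
The function $f(u)=H(v-ue_i)$ has $f'(0)=\log(v_i/n)$. For $0\le u\le k$, it satisfies
$$f''(u)=-\frac{n-v_i}{(v_i-u)(n-u)}\le-\frac{n-v_i}{v_in}\le-\frac1{3v_i}.$$
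Taylor's theorem now gives (9).

**The deficits are small on average.** By (9) with $k=1$, for each $x\in Y$ we can write
$$|N_i(x)\cap Y|=(1-\varepsilon_i(x))\,q_i|Y|,\qquad0\le\varepsilon_i(x)\le1.$$
These degrees sum to $|Y|-1$, while $\sum_iq_i=e^\gamma$. Therefore
$$\sum_iv_i\varepsilon_i(x)=n\Big(1-e^{-\gamma}+\frac{e^{-\gamma}}{|Y|}\Big)\le2\gamma T.$$

The nonnegative integers $\lceil v_i\varepsilon_i(x)\rceil$ thus have sum at most $2\gamma T+\ell\le3\gamma T$. The number of vectors of $\ell$ nonnegative integers with sum at most $3\gamma T$ is
$$\binom{\lfloor3\gamma T\rfloor+\ell}{\ell}\le2^{4\gamma T}\le e^{TD/8}.$$
By (8) and the pigeonhole principle, there are a set $X\subseteq Y$ and integers $s_i\ge0$ such that
$$\log|X|\ge\frac{TD}8,\qquad\sum_is_i\le3\gamma T,\qquad d_i(X,Y)\ge\Big(1-\frac{s_i}{v_i}\Big)q_i.\tag{10}$$

**Choosing the spines.** Set
$$k_i=12s_i+\lceil18\gamma v_i\rceil+\lceil\gamma T/\ell\rceil,\qquad I=\{i:k_i\le v_i\}.$$
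We check the hypotheses of Lemma 5.

* By (7), every $k_i$ is at least $18J^2/\gamma$.
* We have $\sum_ik_i\le55\gamma T+2\ell\le57\gamma T$. So (7) and (10) give $\log|X|\ge C_2\ell J^3\sum_ik_i$.
* If $i\in I$, then $s_i/v_i\le1/12$ and $v_i\ge\gamma T/\ell$. So (10) gives $d_i(X,Y)\ge\gamma/(2\ell)\ge\gamma^2$.

Lemma 5 therefore produces a clique $A\subseteq Y$ of some colour $i$ and size $k_i$. Admissibility forces $k_i\le v_i$, so $i\in I$. Since $1-s_i/v_i\ge e^{-2s_i/v_i}$, the lemma gives
$$|N_i(A)\cap Y|\ge q_i^{k_i}\exp\Big(-k_i\Big(\frac{2s_i}{v_i}+3\gamma\Big)\Big)|Y|.$$
But by the definition of $k_i$,
$$\frac{k_i}{6v_i}>\frac{2s_i}{v_i}+3\gamma.$$
This contradicts (9) and proves Theorem 2. ∎

### Proof of Theorem 1

Apply Theorem 2 with $t_1=\dots=t_\ell=t-1$ and $N=r(t;\ell)-1$. Then $T=\ell(t-1)$ and $D=\log\ell\ge L/2$. The hypothesis on $T$ holds once $t$ is a sufficiently large constant multiple of $\ell^2L^6$. With $c$ as in Theorem 2, we obtain
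$$r(t;\ell)\le2N\le2\,\ell^{\ell(t-1)}\exp\Big(-\frac{c(t-1)}{2L^2}\Big)\le\ell^{\ell t}\exp\Big(-\frac{ct}{4L^2}\Big).\qquad∎$$

## 5. Erdős's problem

Write $R(a,b)=R(b,a)$ for the two-colour Ramsey number. We use three known results.

* **Sawin** [S, Lemma 6 and the proof of Lemma 7]. For every $y\in[0,1]$,
$$c_{s,t}\ge(1-y)^{\binom s2}y^{s(t-2)}.\tag{11}$$
* **Bradač** [B, Theorem 1.1]. For fixed $a\ge3$,
$$R(a,b)=\Omega_a\big(b^{a-1}/(\log b)^{2a-4}\big).\tag{12}$$
* **Bradač** [B, Theorem 1.3]. If $a\to\infty$ and $b/a\to\infty$, then
$$R(a,b)\ge(b/a)^{(1-o(1))a}.\tag{13}$$

*Proof of Theorem 3.* Taking $y=t/(s+t)$ in (11) gives
$$\log\frac1{c_{s,t}}\le\binom s2\log\Big(1+\frac ts\Big)+s(t-2)\log\Big(1+\frac st\Big).$$
The first term is at most $st/2$, and the second is at most $s^2$. This proves the required lower bound on $c_{s,t}$ in all four cases.

*Upper bounds in cases 1 and 3.* Take a graph on $n=R(s,t)-1$ vertices with no $K_t$ and no independent set of size $s$. An independent set of size $j$ has fewer than $R(s-j,t)$ extensions by one further vertex. So for each $j\le s-1$, there are at most $\prod_{i=2}^sR(i,t)$ ordered independent sets of size $j$.

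An $s$-tuple of vertices is determined by its pattern of equalities and the ordered list of its distinct entries. There are at most $s^s$ patterns. For $i\le s\le t$, the Erdős–Szekeres bound gives
$$R(i,t)\le\binom{t+i-2}{i-1}\le\Big(\frac{2et}{i-1}\Big)^{i-1}.$$
Hence
$$c_{s,t}\le\frac{s^s}{n^s}\prod_{i=2}^sR(i,t)\le e^{O(s^2)}\,(t/s)^{\binom s2}\,n^{-s}.$$
Substituting (12) proves case 1, and substituting (13) proves case 3.

*Upper bounds in cases 2 and 4.* We argue as in [S, Lemma 4]. Fix $0<\eta<1$ and put $a=\lceil\eta s\rceil$. Take a $K_t$-free graph on $n=R(a,t)-1$ vertices with no independent set of size $a$. Every independent set lies in some set of $a$ vertices, so
$$c_{s,t}\le\binom na\Big(\frac an\Big)^s\le e^a\Big(\frac an\Big)^{s-a}.$$
In case 2, (12) gives $\log(n/a)\ge(t-2-o(1))\log s$. In case 4, (13) gives $\log(n/a)\ge(1-o(1))\,t\log(s/t)$. Letting $\eta\to0$ completes the proof. ∎
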